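\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\E{\mathbb E}\def\T{\mathbb T}
\def\F{\mathcal F}\def\CC{\mathcal C}\def\CL{\mathcal L}\def\HH{\mathbf H}
\def\one{\mathbf 1}\def\eps{\varepsilon}
\def\scal#1{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\He}{He}

\begin{document}
\title{Canonical commutation relations for the $\Phi^4_3$ field}
\author{Claude}
\date{Autonomous unpublished manuscript}

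\begin{abstract}
The $\Phi^4_3$ measure is singular with respect to the Gaussian free field and with respect to its own smooth translates. We show that the law of its time-zero field is nevertheless quasi-invariant under smooth compactly supported shifts, in infinite volume and for all values of the parameters. For the plus and minus states, for nonzero external field, and throughout the high temperature region, we prove that the time-zero fields generate the physical Hilbert space and that, together with their time derivatives, they satisfy the Weyl relations. These representations are not locally Fock. In fact, two $\Phi^4_3$ vacuum measures are locally equivalent if their coupling constants agree and locally singular otherwise.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We prove that the infinite-volume $\Phi^4_3$ field is a canonical quantum field theory at every value of the coupling constant. Its Euclidean measure is formally given by
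\[
\nu(d\phi)\propto\exp\Big(-\int_{\R^3}\tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac12(r-\infty)\phi^2-h\phi\Big)\,d\phi\;.
\]
The Osterwalder--Schrader construction produces from $\nu$ a Hilbert space and a Hamiltonian $\HH$. It does not say whether these are the objects prescribed by canonical quantisation. In Araki's formulation \cite{Ara}, that prescription concerns the \emph{vacuum measure} $\mu$, which is the law of the time-zero field $\varphi=\phi(0,\cdot)$:
\begin{equation}\label{e:canon}\begin{array}{c}
\mbox{\it The Hilbert space is $L^2(\mu)$, the shifts $\varphi\mapsto\varphi+g$ preserve the null sets of $\mu$,}\\
\mbox{\it and they are generated by the momenta $\pi(g)=i[\HH,\varphi(g)]$.}
\end{array}\end{equation}

In two space-time dimensions, the study of \eqref{e:canon} rests on local absolute continuity with respect to the free field, see \cite{GJ,AHK77,AHK79}. This tool is lost in three dimensions. The $\Phi^4_3$ measure is singular with respect to the free field \cite{BG}, and Hairer, Kusuoka and Nagoji \cite{HKN} showed that such singularity is a general feature of singular SPDEs. The time-zero law is singular as well \cite{AL,BGu}. Moreover, Hairer showed that the $\Phi^4_3$ measure on the torus is singular with respect to each of its nonzero smooth translates \cite[Question~1]{FP}. One might therefore expect \eqref{e:canon} to fail.

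Our main results, Theorems~\ref{thm:measure} and~\ref{thm:canon}, show that \eqref{e:canon} holds. They also identify what replaces absolute continuity with respect to the free field: the local measure class of $\nu$, and that of $\mu$, determines $\lambda$ and depends on nothing else.

\begin{rem}
A count of regularities explains why $\mu$ and $\nu$ behave differently. The Cameron--Martin space of the free field is $H^1$, and that of its trace on a plane is $H^{1/2}$. The leading non-Gaussian term of $\phi$ has regularity just below $\frac12$. It misses both spaces, and this causes the singularity studied in \cite{HKN}. The response of $\phi$ to a smooth perturbation has regularity just below $1$. It still misses $H^1$, but its trace lies in $H^{1/2}$.
\end{rem}

The closest earlier results have a spatial cutoff. Glimm \cite{Gli} constructed the cutoff Hamiltonian on a non-Fock space by a dressing transformation, and Weyl systems on such spaces were studied in \cite{Fab,EO}. Barashkov and Gunaratnam \cite{BGu} proved a Markov property on cylinders and realised the Hamiltonian on $\T^2$ on the $L^2$ space of a singular boundary measure. To our knowledge, none of the three assertions in \eqref{e:canon} was known for the infinite-volume theory, even at weak coupling. We do not address irreducibility of the Weyl system, or essential self-adjointness on cylinder functions. Rotation invariance is neither used nor proved.

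The proof has three parts. First, on a torus, we steer the stochastic quantisation equation by an adapted control so that its trace moves by exactly $g$. This uses the transformation of Jagannath and Perkowski \cite{JP} and the time shift of Mattingly and Suidan \cite{MS}, see also \cite{CHT}. The new point is to track a rough target only in a shrinking slab around the plane, which has finite cost.

Second, we pass to infinite volume and identify the Hilbert space by conditioning on noisy observations of the lattice field. This is stochastic localisation \cite{Eld,EM}. The idea of controlling it by the Ding--Song--Sun inequality \cite{DSS} is due to Bauerschmidt and Dagallier \cite{BD}. We let the strength of the observation vary in space, and prove that a strongly observed region, even a single plane, screens correlations. Our use of monotonicity in $h$ is in the spirit of the lattice arguments of \cite{Fol,Gol}.

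Third, a sum rule shows that $\pi(g)$ can be applied to the vacuum. It combines the infrared bound with the spectral representation, a combination also found in \cite{Sok}. The statistic which detects $\lambda$ is a version on the plane of the one in \cite{HKN}.

Section~\ref{sec:not} fixes the notations. Section~\ref{sec:main} states the main results and derives them from five lemmas. Section~\ref{sec:app} contains applications, and Section~\ref{sec:lem} the proofs of the lemmas. The published results that we use are listed as (A1)--(A7) in Appendix~\ref{app:known}. Appendix~\ref{app:two} proves the required bounds on two-point functions.

\section{Notations}\label{sec:not}

\begin{itemize}[leftmargin=*]
\item Constants $K,c>0$, and those implicit in $\lesssim$, may depend on $\lambda$, $r$ and fixed test functions. They never depend on the mesh, and they depend on the size of the torus only when the torus is fixed.
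\item We write $x=(x_0,\mathbf x)\in\R\times\R^2$, $\Pi=\{x_0=0\}$, $Q_R=[-R,R]^3$, and $Q_R^\circ$ for its interior.
\item Let $\Lambda=(\eps\Z/L\Z)^3$ with $\eps\in2^{-\N}$ and $L\in2\N$, $L\ge10$. On $\Lambda$, the symbols $\int$ and $\int_\Pi$ mean $\eps^3\sum$ and $\eps^2\sum_\Pi$, and $\Delta$ is the nearest neighbour Laplacian. Lattice functions are identified with piecewise constant functions.
\item $C_s$ is the kernel of $(s-\Delta)^{-1}$. For $\lambda>0$, the counterterm is $a_\eps=-3\lambda C_1(0)+6\lambda^2\int C_1^3$, computed on $\eps\Z^3$.
\item For functions $V,j$ on $\Lambda$, we write $\scal\cdot_{V,j}$ for the probability measure proportional to
\[
\exp\Big(-\int\tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac12(V+a_\eps)\phi^2-j\phi\Big)\,d\phi\;.
\]
The value $V(x)=\infty$ means that $\phi(x)=0$. We set $G_V(x,z)=\scal{\phi(x)\phi(z)}_{V,0}$, also viewed as an integral operator, and write $G^s(x-z)$ when $V\equiv s$. The magnetisation is $M(h)=\scal{\phi(0)}_{r,h}$.
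\item A \emph{cylinder function} is $F=\Psi(\phi(f_1),\dots,\phi(f_k))$ with $\Psi\in C_b^\infty$ and $f_i\in C_c^\infty$. It is \emph{dominated} by $f=\|\nabla\Psi\|_\infty\sum|f_i|$, in the sense that $\phi(f)\pm F$ are increasing. Its $L^2$ gradient is $DF$, and $D_gF=\scal{DF,g}$. The same terms are used on $\R^2$.
\item For $U$ open, $\F_U$ is generated by the $\phi(f)$ with $f\in C_c^\infty(U)$. Measurability is understood up to null sets.
\end{itemize}

\section{Main results and their proofs}\label{sec:main}

\begin{defn}
A \emph{state} with parameters $(\lambda,r,h)\in(0,\infty)\times\R^2$ is a weak limit $\nu$ on $\mathcal D'(\R^3)$ of measures $\nu_n=\scal\cdot_{r,h_n}$ with $\eps_n\to0$, $L_n\to\infty$ and $h_n\to h$. It is a \emph{phase} if, for one choice of sign, the magnetisations satisfy
\begin{equation}\label{e:phase}
\lim_{\eta\downarrow0}\limsup_{n\to\infty}|M_n(h_n\pm\eta)-M_n(h_n)|=0\;.
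\end{equation}
\end{defn}

Phases exist for all parameters. They include the plus and minus states, all states with $h\ne0$, and all states in the high temperature region, see Section~\ref{sec:phases}.

By (A1) and Lemma~\ref{lem:two}, the variables $\phi(f)-\nu_n(\phi(f))$ are uniformly sub-Gaussian. Hence $M_n(h_n)$ is bounded and all moments converge. Every state is invariant under translations and under the symmetries of the cube, and is reflection positive. It also inherits Gaussian domination (A3). Thus the sharp-time fields $\phi_t(g)=\phi(\delta_t\otimes g)$ exist, as almost sure limits of dyadic mollifications, and they are the limits in law of their lattice versions, jointly with $\phi$. For $t_0<t_1<\dots<t_k$, one has
\begin{equation}\label{e:incr}
\E\exp\Big(\sum_i\theta_i\big(\phi_{t_i}(g)-\phi_{t_{i-1}}(g)\big)\Big)\le\exp\Big(\tfrac12\|g\|_{L^2}^2\sum_i\theta_i^2(t_i-t_{i-1})\Big)\;.
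\end{equation}
In particular $t\mapsto\phi_t(g)$ has a continuous version. We write $\mu$ for the law of $\phi_0$, $\varphi$ for the coordinate on $\mathcal D'(\R^2)$, and $\mu_g$ for the law of $\phi_0+g$.

\begin{thm}\label{thm:measure}
Let $\nu$ and $\nu'$ be states with parameters $(\lambda,r,h)$ and $(\lambda',r',h')$.
\begin{enumerate}[label=(\roman*)]
\item For every $g\in C_c^\infty(\R^2)$, the measures $\mu_g$ and $\mu$ are equivalent.
\item On every nonempty bounded open subset of $\R^2$, the restrictions of $\mu$ and $\mu'$ are equivalent if $\lambda=\lambda'$ and mutually singular otherwise. They are singular with respect to the time-zero free field. The same statements hold for $\nu$ and $\nu'$ on nonempty bounded open subsets of $\R^3$.
\end{enumerate}
\end{thm}

By (i), we can define unitary operators on $L^2(\mu)$ by
\[
\big(U(g)\psi\big)(\varphi)=\psi(\varphi+g)\Big(\frac{d\mu_{-g}}{d\mu}(\varphi)\Big)^{1/2}\;.
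\]

\begin{thm}\label{thm:canon}
Let $\nu$ be a phase, and let $f,g\in C_c^\infty(\R^2)$ be real.
\begin{enumerate}[label=(\roman*)]
\item The map $F\mapsto\E[F|\phi_0]$ identifies the Osterwalder--Schrader Hilbert space of $\nu$ with $L^2(\mu)$. That is, the vacuum is cyclic for the time-zero fields.
\item There are self-adjoint operators $\pi(g)$ with $U(sg)=e^{is\pi(g)}$, and
\[
e^{i\pi(f)}e^{i\pi(g)}=e^{i\pi(f+g)}\;,\qquad e^{i\pi(g)}e^{i\varphi(f)}=e^{i\scal{f,g}}e^{i\varphi(f)}e^{i\pi(g)}\;.
\]
\item The space $\mathcal A=D(\HH)\cap L^\infty(\mu)$ is a core for $\HH$ and is contained in $D(\pi(g))$. For $\chi,\psi\in\mathcal A$,
\begin{equation}\label{e:heis}
\scal{\chi,\pi(g)\psi}=i\scal{\HH\chi,\varphi(g)\psi}-i\scal{\varphi(g)\chi,\HH\psi}\;.
\end{equation}
Furthermore, $\|\pi(g)1\|\lesssim\|g\|_{H^{1/2}}$.
\item Every cylinder function $F$ belongs to $\mathcal A$, and $\scal{F,\HH F}=\frac12\int\|DF\|_{L^2}^2\,d\mu$.
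\end{enumerate}
\end{thm}

We now state five lemmas, which are proved in Section~\ref{sec:lem}. Let $\nu_L^\lambda$ be the $\Phi^4_3$ measure on $\T^3_L=(\R/L\Z)^3$ with $r=1$ and $h=0$, see (A6), and let $\nu^0_L$ be the free field of mass one. The first lemma reduces local questions to the torus.

\begin{lemm}\label{lem:compare}
Let $R\in\N$. Let $\scal\cdot$ and $\scal\cdot'$ be lattice measures with the same $\eps,\lambda,r$ and constant external fields, on tori of sides at least $2R+10$. Suppose that their fields and magnetisations are bounded in absolute value by $M\ge1$. Then, for all $N>0$ and all measurable functions $0\le F\le1$ of the field in $Q_R$,
\begin{equation}\label{e:compare}
\scal F\le K_RM^2/N+e^N\big(\scal F'\big)^{1/2}\;.
\end{equation}
Moreover, every state with coupling $\lambda$ is equivalent to $\nu_L^\lambda$ on $\F_{Q_R^\circ}$ if $L\ge2R+10$.
\end{lemm}

\begin{lemm}\label{lem:shift}
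Let $g\in C^\infty(\T_L^3)$ and let $O$ be an open set disjoint from $\supp g$. Under $\nu_L^\lambda$, the law of $(\phi_0+g|_\Pi,\phi|_O)$ is absolutely continuous with respect to that of $(\phi_0,\phi|_O)$.
\end{lemm}

\begin{lemm}\label{lem:detect}
For every nonempty open $U\subset\T^2_L$, there is a Borel function of $\phi_0|_U$ which, for every $\lambda\ge0$, equals $\lambda$ almost surely under $\nu_L^\lambda$.
\end{lemm}

\begin{lemm}\label{lem:cond}
\begin{enumerate}[label=(\roman*)]
\item Let $\nu$ be a state, let $R\ge3$ be an integer and let $O=Q^\circ_{R+2}\setminus Q_{R-2}$. If $F$ is bounded and $\F_{Q_R^c}$-measurable, then $\E[F|\F_{Q^\circ_{R+2}}]$ is $\F_O$-measurable.
\item Let $\nu$ be a phase. If $F$ is bounded and $\F_{\{x_0>0\}}$-measurable, then $\E[F|\F_{\{x_0<0\}}]$ is a function of $\phi_0$.
\end{enumerate}
\end{lemm}

The point of (ii) is that only the trace $\phi_0$ appears, rather than the field in a neighbourhood of the plane.

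\begin{lemm}\label{lem:spec}
For every state and real $g\in C_c^\infty(\R^2)$, one has $\E[\phi_0(g)\phi_t(g)]=\int e^{-\omega|t|}\sigma_g(d\omega)$ for a positive measure $\sigma_g$ on $[0,\infty)$ with
\[
\int\omega\,d\sigma_g=\tfrac12\|g\|_{L^2}^2\;,\qquad\int\omega^2\,d\sigma_g\lesssim\|g\|_{H^{1/2}}^2\;.
\]
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Part (ii) follows from Lemmas~\ref{lem:compare} and~\ref{lem:detect}, together with the classical local equivalence of massive free fields with $\nu^0_L$. For an open subset of $\R^3$, first translate it so that it meets $\Pi$.

For (i), extend $g$ to a smooth function supported in some $Q^\circ_{R-2}$. Put $Q=Q^\circ_{R+2}$ and $O=Q\setminus Q_{R-2}$. By Lemmas~\ref{lem:shift} and~\ref{lem:compare}, the law under $\nu$ of $(\phi_0|_Q+g,\phi|_O)$ has a density with respect to that of $(\phi_0|_Q,\phi|_O)$. We view this density as an $\F_Q$-measurable random variable $\varrho$.

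Let $F_1$ and $F_2$ be bounded functions of $\phi_0|_Q$ and $\phi_0|_{Q_R^c}$ respectively. Then $F_2(\phi_0+g)=F_2(\phi_0)$, and $X=\E[F_2|\F_Q]$ is a function of $\phi|_O$ by Lemma~\ref{lem:cond}(i). Hence
\[
\E\big[(F_1F_2)(\phi_0+g)\big]=\E\big[F_1(\phi_0+g)X\big]=\E\big[F_1(\phi_0)X\varrho\big]=\E\big[(F_1F_2)(\phi_0)\varrho\big]\;.
\]
By the monotone class theorem, $\mu_g$ has density $\E[\varrho|\phi_0]$ with respect to $\mu$. Applying this also to $-g$ gives equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canon}]
\emph{Step 1: the Hilbert space.} The field $\phi_0$ is measurable with respect to either open half-space. By Lemma~\ref{lem:cond}(ii), the two half-spaces are conditionally independent given $\phi_0$. If $\Theta$ denotes time reflection and $F_1,F_2$ depend on positive times, it follows that
\[
\E[\overline{\Theta F_1}\,F_2]=\scal{\E[F_1|\phi_0],\E[F_2|\phi_0]}_{L^2(\mu)}\;.
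\]
This proves (i). It also shows that $(\phi_t)$ is a reversible Markov process with semigroup $e^{-t\HH}$. This semigroup preserves $L^\infty$, so $\mathcal A$ is dense and invariant, and therefore a core.

\emph{Step 2: the generator.} By Lemma~\ref{lem:spec}, $\varphi(g)\in D(\HH)$, and $b_g=-\HH\varphi(g)$ satisfies $\|b_g\|\lesssim\|g\|_{H^{1/2}}$. Therefore
\[
w_t(g)=\phi_t(g)-\phi_0(g)-\int_0^tb_g(\phi_s)\,ds
\]
is a continuous square integrable martingale with stationary increments. Its quadratic variation $q_t$ has mean $2t\scal{\varphi(g),\HH\varphi(g)}=t\|g\|_{L^2}^2$.

Take $t_i=it/k$ in \eqref{e:incr} and average over independent centred Gaussians $\theta_i$ of variance $2$. For large $k$, this gives
\[
\E\exp\sum_i\big(\phi_{t_i}(g)-\phi_{t_{i-1}}(g)\big)^2\le\big(1-2t\|g\|_{L^2}^2/k\big)^{-k/2}\;.
\]
By Fatou's lemma, $\E e^{q_t}\le e^{\E q_t}$, so $q_t$ is deterministic. Thus $w$ is a cylindrical Brownian motion. By It\^o's formula, a cylinder function $F=\Psi(\varphi(g_1),\dots,\varphi(g_k))$ belongs to $D(\HH)$, with
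\[
\HH F=-\tfrac12\sum_{i,j}\scal{g_i,g_j}\,\partial_{ij}\Psi-\sum_ib_{g_i}\partial_i\Psi\;.
\]
The identity $\int\HH(F^2)\,d\mu=0$ now gives (iv).

\emph{Step 3: the commutator.} For real $\chi,\psi\in\mathcal A$, set
\[
B(\chi,\psi)=\scal{\varphi(g)\chi,\HH\psi}-\scal{\HH\chi,\varphi(g)\psi}=\lim_{t\downarrow0}\frac1t\,\E\big[\chi(\phi_0)\psi(\phi_t)\big(\phi_t(g)-\phi_0(g)\big)\big]\;.
\]
Write $\psi(\phi_t)=\psi(\phi_0)+\delta\psi$. The first term contributes $\scal{\chi,b_g\psi}$. For the second term, note that
\[
\E(\delta\psi)^2\le2t\scal{\psi,\HH\psi}\;,\qquad\big\|\chi(\phi_0)\big(\phi_t(g)-\phi_0(g)\big)\big\|_{L^2}=\sqrt t\,\|\chi\|\,\|g\|_{L^2}+O(t)\;.
\]
Hence $|B(\chi,\psi)|\le K_\psi\|\chi\|$, and $B(\chi,\psi)=\scal{\chi,A\psi}$ for an antisymmetric operator $A\colon\mathcal A\to L^2(\mu)$. For cylinder functions, It\^o's formula gives $AF=D_gF+b_gF$. In particular, $\scal{1,AF}=-\scal{A1,F}$ reads
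\begin{equation}\label{e:ibp}
\int D_gF\,d\mu=-2\int b_gF\,d\mu\;.
\end{equation}

\emph{Step 4: the momentum.} Let $g\ne0$, choose a test function $e$ with $\scal{e,g}=1$, and write $\varphi=\varphi'+sg$ with $s=\varphi(e)$. Let $\mu^\perp$ be the law of $\varphi'$. Testing \eqref{e:ibp} with products $F_1(\varphi')F_2(s)$ shows that, for almost every $\varphi'$, the conditional law of $s$ has an absolutely continuous density $p$ with $p'=2b_gp$. Since $b_g\in L^2(\mu)$, we get $\sqrt p\in H^1(\R)$ and $(\sqrt p)'=b_g\sqrt p$.

By Theorem~\ref{thm:measure}(i), the set $\{p>0\}$ is invariant under rational translations up to null sets, so it has full Lebesgue measure. Thus $\psi\mapsto\psi\sqrt p$ is unitary from $L^2(\mu)$ \emph{onto} $L^2(\mu^\perp\otimes ds)$. It turns $U(sg)$ into translation. Hence $U(sg)$ is strongly continuous, and its generator $i\pi(g)$ corresponds to $\partial_s$ with domain $L^2(\mu^\perp;H^1(\R))$. The Weyl relations follow from the definition of $U$.

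Finally, let $\psi\in\mathcal A$. We have $\scal{F,A\psi}=-\scal{AF,\psi}$ and $(AF)\sqrt p=(F\sqrt p)'$ for all cylinder functions $F$. Therefore, on almost every line, $(\psi\sqrt p)'=(A\psi)\sqrt p$ in the open set $\{p>0\}$. Since $\psi$ is bounded, $\psi\sqrt p$ vanishes at the finite endpoints of the components of this set, so it belongs to $H^1(\R)$. Hence $\psi\in D(\pi(g))$ and $i\pi(g)\psi=A\psi$. This is \eqref{e:heis}, and $\|\pi(g)1\|=\|b_g\|$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The phases of the model}\label{sec:phases}

\begin{cor}
For every $(\lambda,r,h)$ there is a phase, and hence a $\Phi^4_3$ theory satisfying \eqref{e:canon}. Every state is a phase if $h\neq0$, or if $\sup_{\eps,L}\int G^r<\infty$.
\end{cor}

\begin{proof}
Let $\eps_n\to0$ and $L_n\to\infty$. We first show that $M_n(1)$ is bounded. Otherwise, for every $M\ge1$, we can find $h_n\in[0,1]$ with $M_n(h_n)=M$ along a subsequence. Fix a test function $f$ of integral one. The variance of $\phi(f)$ is bounded independently of the field, so $\nu_n(\phi(f)\ge M/2)\ge\frac34$ for large $M$. Apply \eqref{e:compare} with $N=4K_RM^2$, comparing with a fixed large torus at zero field. The limiting measure on that torus gives the event $\{\phi(f)\ge M/2\}$ probability at least $\frac14e^{-8K_RM^2}$. This contradicts the quartic tails in (A6).

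Since $M_n$ is odd and concave on $[0,\infty)$, it is therefore locally bounded, uniformly in $n$. This gives tightness of the lattice measures. For $h>0$, concavity gives $0\le M_n(h_n+\eta)-M_n(h_n)\le\eta M_n(h_n)/h_n$, which implies \eqref{e:phase}. The case $h<0$ is symmetric. If $\int G^r$ is bounded, then so is $M_n'$ by (A1).

For $h=0$ and general $r$, pass to a subsequence along which $M_n\to M_\infty$ on $(0,\infty)$. Let $h_n\downarrow0$ so slowly that $M_n(h_n)\to M_\infty(0+)$. Then \eqref{e:phase} holds. The resulting limits are the plus states, and their images under $\phi\mapsto-\phi$ are the minus states.
\end{proof}

\subsection{The Cameron--Martin space of the vacuum}

Although $\mu$ is singular with respect to the free vacuum measure, it admits the same local shifts.

\begin{cor}
Let $\nu$ be a phase. If $g\in H^{1/2}(\R^2)$, then $\mu_g$ and $\mu$ are equivalent. If $g$ is a compactly supported distribution outside $H^{1/2}(\R^2)$, then they are mutually singular.
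\end{cor}

\begin{proof}
For test functions $g,g'$, Theorem~\ref{thm:canon} gives
\[
\|\mu_g-\mu_{g'}\|_{\rm TV}\lesssim\|U(g-g')1-1\|\le\|\pi(g-g')1\|\lesssim\|g-g'\|_{H^{1/2}}\;.
\]
Absolute continuity is preserved under limits in total variation, and the first claim follows. For the second, choose test functions $f_k$ supported in a fixed ball with $\scal{g,f_k}=1$ and $\|f_k\|_{H^{-1/2}}\le2^{-k}$. By the infrared bound (A3), $\varphi(f_k)$ tends almost surely to $0$ under $\mu$ and to $1$ under $\mu_g$.
\end{proof}

\subsection{Failure of the locally Fock property}

\begin{cor}
Let $U\subset\R^2$ be open and nonempty. The representations of the Weyl relations over $C_c^\infty(U)$ given by two phases with different coupling constants are disjoint. Each of them is disjoint from the Fock representation.
\end{cor}

\begin{proof}
A bounded operator which intertwines the $e^{i\varphi(f)}$ for $f\in C_c^\infty(U)$ intertwines all bounded Borel functions of $\varphi|_U$. Apply this to the indicator of a set separating the two measures, given by Theorem~\ref{thm:measure}(ii). It follows that the operator vanishes.
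\end{proof}

\section{Proofs of lemmas}\label{sec:lem}

\subsection{The torus}

We use the solution $u=Z-\lambda Y+e^{-W}(X+v)$ described in (A7), with $\kappa=1/100$. By (A6), the law of $u(1)$ is equivalent to $\nu_L^\lambda$, so it suffices to prove Lemmas~\ref{lem:shift} and~\ref{lem:detect} for $u(1)$.

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
Let $\beta=1+2\kappa$ and $N\ge1$. Let $\mathfrak t$ be the first time $t$ at which one of the following norms over $[0,t]$ exceeds $N$: the parabolic $(1-\kappa)$-H\"older norm of $W$, the norms of the $A_i$ in $\CC^{-1/2-\kappa}$, and the norm of $v$ in $\CC^\beta$. We work on $[1-T,1]$ up to time $\mathfrak t$, with a deterministic $T\le\frac14$ to be chosen. Implicit constants depend on $N$ but not on $T$. Put $\ell=\ell(t)=\sqrt{1-t}$.

\emph{The target.} Fix a smooth probability density $\eta$ with compact support in $(0,1)\times\R^3$, and define the adapted process
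\[
a_t(x)=\int\eta(s,z)\,e^{W(t-\ell^2s,\,x-\ell z)}\,ds\,dz\;.
\]
The H\"older bound on $W$ gives $\|a_t\|_{\CC^\beta}\lesssim\ell^{-3\kappa}$ and $\|\nabla^i\partial_ta_t\|_\infty\lesssim\ell^{-1-i-\kappa}$ for $i\le2$. Let $\zeta\in C_c^\infty((-1,1))$ with $\zeta(0)=1$, and set
\[
\gamma_t(x)=g(x)\Big(\frac{t-1+T}T\,a_{1-T}(x)+\int_{1-T}^t\zeta\Big(\frac{x_0}{\ell(s)}\Big)\partial_sa_s(x)\,ds\Big)\;.
\]
The integrand is supported in a slab of volume $O(\ell(s))$, and its spatial derivatives of order $i\le2$ are $O(\ell(s)^{-1-i-\kappa})$. Integrating in $s$, we get
\begin{equation}\label{e:gamma}
\|\gamma_t\|_{\CC^\beta}\lesssim\ell^{-3\kappa}\;,\qquad\|\CL\gamma_t\|_{L^2}\le K_{N,T}\,\ell^{-1/2-\kappa}\;.
\end{equation}
The second bound is square integrable in $t$. Moreover $\gamma_{1-T}=0$. On $\{\mathfrak t>1\}$, $\gamma_t$ converges uniformly to a continuous function $\gamma_1$, which vanishes on $O$ and equals $ge^{W(1)}$ on $\Pi$.

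\emph{The control.} Let $P_t=e^{t(\Delta-1)}$, and consider the equation
\begin{equation}\label{e:volterra}
z_t=\int_{(2t-1)\vee(1-T)}^tP_{t-s}\mathcal R_s\,ds\;,\qquad\mathcal R_s=\mathcal N_s(v_s+\gamma_s+z_s)-\mathcal N_s(v_s)\;.
\end{equation}
The map $\mathcal N_s\colon\CC^\beta\to\CC^{-1/2-\kappa}$ is a cubic polynomial with bounded coefficients. On the ball $\|z_s\|_{\CC^\beta}\le1$, both the norm of $\mathcal R_s$ and its Lipschitz constant in $z_s$ are therefore $O((1-s)^{-9\kappa/2})$. The operator $P_{t-s}\colon\CC^{-1/2-\kappa}\to\CC^\beta$ has norm $O((t-s)^{-3/4-3\kappa/2})$, and the interval of integration has length at most $1-t$. Hence, for small $T$, \eqref{e:volterra} is a contraction on the unit ball of $L^\infty_t\CC^\beta$. Its solution is adapted and satisfies $\|z_t\|_{\CC^\beta}\lesssim(1-t)^{1/4-6\kappa}$.

Differentiating \eqref{e:volterra}, we see that $\tilde v=v+\gamma+z$ solves $\CL\tilde v=\mathcal N(\tilde v)+e^Wk$, where
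\[
k_t=e^{-W(t)}\big(\CL\gamma_t-2\,\one_{t>1-T/2}\,P_{1-t}\mathcal R_{2t-1}\big)\;.
\]
Set $k=0$ outside $[1-T,\mathfrak t\wedge1)$. Since $\|P_{1-t}\mathcal R_{2t-1}\|_\infty\lesssim(1-t)^{-1/4-5\kappa}$, \eqref{e:gamma} shows that the adapted process $k$ has a deterministic bound in $L^2([0,1]\times\T^3_L)$.

\emph{Conclusion.} By Girsanov's theorem, $\xi+k/\sqrt2$ is a white noise under an equivalent probability measure. Let $\tilde u$ be the solution that it drives, so that the laws of $\tilde u(1)$ and $u(1)$ are equivalent. We claim that $\tilde u=u+e^{-W}(\gamma+z)$ on $[1-T,1)$ when $\mathfrak t>1$.

Indeed, for the mollified equation, shifting the noise adds the forcing $k^\delta$, which becomes $e^{W^\delta}k^\delta$ after the transformation in (A7). On $[0,t]$ with $t<1$, the function $k$ is bounded and uniformly H\"older in space. By stability of \eqref{e:JP}, the transformed solutions converge there in probability to $\tilde v$. Convergence in probability is the same under both measures, which proves the claim.

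Letting $t\to1$ gives $\tilde u(1)=u(1)+e^{-W(1)}\gamma_1$ on $\{\mathfrak t>1\}$. The added function is continuous, equals $g$ on $\Pi$, and vanishes on $O$. Thus, on this event, the shifted pair almost surely avoids any null set of the unshifted pair. Finally, $\mathbb P(\mathfrak t>1)\to1$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:detect}]
We restrict all fields at time $1$ to $\Pi$. Then $\phi_0=Z-\lambda Y+w$ with $w\in\CC^{1-\kappa}$. Let $\Delta_j$ be Littlewood--Paley blocks on $\T_L^2$, with symbols $\varrho_j=\varrho(2^{-j}\cdot)$, where $\varrho$ is smooth, radial, positive for $\frac12<|k|<2$ and zero elsewhere. Set
\[
\sigma_j^2=\E(\Delta_jZ)^2\simeq2^j\;,\qquad z_j=\Delta_jZ/\sigma_j\;,\qquad y_j=2^j\Delta_jY/\sigma_j\;.
\]
Both $\|z_j\|_\infty$ and $\|y_j\|_\infty$ are $O(2^{j\kappa})$, almost surely and in $L^2$. Take $\chi,\tilde\chi\in C_c^\infty(U)$ with $\int\chi=1$ and $\tilde\chi=1$ near $\supp\chi$. With $\He_k$ the Hermite polynomials, define
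\[
S_j=2^j\int\chi\,\He_4\big(\Delta_j(\tilde\chi\phi_0)/\sigma_j\big)\;.
\]
Removing $\tilde\chi$ changes $S_j$ by less than any power of $2^{-j}$. Since $2^j\|\Delta_jw\|_\infty/\sigma_j\lesssim2^{-j(1/2-\kappa)}$, expanding the polynomial gives, almost surely,
\begin{equation}\label{e:expand}
S_j=T_j-4\lambda\,\Xi_j+O(2^{-j/4})\;,\qquad T_j=2^j\int\chi\He_4(z_j)\;,\quad\Xi_j=\int\chi\He_3(z_j)y_j\;.
\end{equation}

The covariance kernel of $z_j$ is bounded by one, and its operator norm on $L^2(\T_L^2)$ and squared Hilbert--Schmidt norm are both $O(4^{-j})$. Hence the $T_j$ are centred with bounded variance. The $T_{3j}$ are independent, so $J^{-1}\sum_{j\le J}T_{3j}\to0$ almost surely.

By Wick's formula, with a sum over the dual lattice of $\T^3_L$ and $\scal p^2=1+|p|^2$,
\[
c_j:=\E\,\Xi_j\simeq\frac{2^j}{\sigma_j^4}\sum_{p_1,p_2,p_3}\frac{\varrho_j(\mathbf p_1+\mathbf p_2+\mathbf p_3)\prod_i\varrho_j(\mathbf p_i)\scal{p_i}^{-2}}{\scal{p_1+p_2+p_3}^2+\sum_i\scal{p_i}^2}\gtrsim1
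\]
for large $j$. Indeed, all terms are nonnegative, and of order $2^{9j}$ of them have size $2^{-8j}$.

To bound the variance of $\Xi_j$, let $\mathsf D_x$ be the Malliavin derivative in the direction of the unit Gaussian $z_j(x)$. Then $\E[\He_3(z_j(x))y_j(x)\Xi_j]=\E\,\mathsf D_x^3(y_j(x)\Xi_j)$. Since $y_j$ is in the third chaos, the term in which all derivatives hit $y_j$ equals $c_j^2$. All other terms contain $\mathsf D_x\Xi_j$. Derivatives are bounded on chaoses of bounded order, so
\[
\Var\Xi_j\lesssim2^{j\kappa}\Big(\int\E|\mathsf D_x\Xi_j|^2dx\Big)^{1/2}\lesssim2^{j\kappa}2^{-j}(\Var\Xi_j)^{1/2}\;,
\]
where the last step uses the operator norm of the covariance of $z_j$. Thus $\Xi_j-c_j\to0$ almost surely. By \eqref{e:expand}, $\sum_{j\le J}S_{3j}/\sum_{j\le J}c_{3j}\to-4\lambda$ almost surely.
\end{proof}

\subsection{Noisy observations}

Let $\phi$ have law $\scal\cdot_{r,h}$. Let $B_t(x)$, $x\in\Lambda$, be Brownian motions of variance $\eps^{-3}t$, independent of each other and of $\phi$, and put $y_t(x)=t\phi(x)+B_t(x)$. For a \emph{profile} $\tau\colon\Lambda\to[0,\infty]$, let $\E_\tau$ and $\Cov_\tau$ denote conditioning on all $y_t(x)$ with $t\le\tau(x)$. Where $\tau=\infty$, this reveals $\phi$. By Bayes' formula, the conditional law on the other sites is $\scal\cdot_{r+\tau,j}$ with
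\begin{equation}\label{e:field}
j(x)=h+y_{\tau(x)}(x)+\eps^{-2}\sum_{z\sim x,\ \tau(z)=\infty}\phi(z)\;.
\end{equation}
If $F$ is dominated by $f$, then (A1) gives
\begin{equation}\label{e:cov}
|\Cov_\tau(F,\phi(z))|\le\Cov_\tau(\phi(f),\phi(z))\le G_{r+\tau}f(z)\;.
\end{equation}
The right-hand side is at most $\|G^rf\|_\infty\le K$, by Lemma~\ref{lem:two}. In particular, for finite $\tau$, the function $\phi\mapsto\E[\E_\tau F\,|\,\phi]$ has gradient bounded pointwise by $K\tau$.

Consider the increasing profiles $\tau_t=\tau+\rho\wedge t$. By the innovation theorem of filtering theory, the new observations at $x$ have drift $\E_{\tau_t}\phi(x)$ until time $\rho(x)$, and their martingale parts $\tilde B_t(x)$ are independent Brownian motions of variance $\eps^{-3}t$, stopped at $\rho(x)$. It\^o's formula gives $d\,\E_{\tau_t}F=\int_{\rho>t}\Cov_{\tau_t}(F,\phi(z))\,d\tilde B_t(z)\,dz$. Hence
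\begin{equation}\label{e:filter}
\E(\E_{\tau+\rho}F-\E_\tau F)^2=\int_0^\infty\!\!\int_{\rho>t}\E\big[\Cov_{\tau_t}(F,\phi(z))^2\big]\,dz\,dt\;.
\end{equation}
By polarisation and the positivity of conditional covariances, we also get
\begin{equation}\label{e:annealed}
\E\Cov_\tau(\phi(f),\phi(z))\le\Cov(\phi(f),\phi(z))\qquad(f\ge0)\;.
\end{equation}
To reveal the field on a set $E$, we use the profile
\begin{equation}\label{e:ramp}
\rho_E(x)=\big(\dist(x,E)^{-8}-1\big)_+\;,
\end{equation}
whose effect on $G_V$ is described in Lemma~\ref{lem:ramp}.

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Constants in this proof may depend on $R$. Let $D=\Lambda\cap Q_{R+4}$ and $\tau=\rho_{\Lambda\setminus D}$. Both measures, restricted to $D$, are mixtures of the same measures $\scal\cdot_{r+\tau,j}$, with $j$ given by \eqref{e:field}.

\emph{Coupling the fields.} Applying the innovation theorem along $\tau_t=\tau\one_D\wedge t$, we write $j=b+g$ with $b(x)=\tilde B_{\tau(x)}(x)$. Here $g(x)$ is the sum of $h$, of $\int_0^{\tau(x)}\E_{\tau_t}\phi(x)\,dt$, and of the boundary term in \eqref{e:field}. By \eqref{e:filter}, (A1) and Lemma~\ref{lem:two}, we have $\E(\E_{\tau_t}\phi(x))^2\le M^2+Kt$ and $\E\phi(z)^2\le M^2+K/\eps$. Since $1+\tau=\eps^{-8}$ next to the boundary,
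\begin{equation}\label{e:g}
\E\,g(x)^2\lesssim M^2(1+\tau(x))^3\;.
\end{equation}
The law of $b$ is the same for both measures. We can therefore couple their fields so that $j-j'=g-g'$.

\emph{Comparing two fields.} Fix $j$ and $j'$. Observe samples of $\scal\cdot_{r+\tau,j}$ and $\scal\cdot_{r+\tau,j'}$ with fresh noise along $\sigma\wedge t$, where $\sigma=\rho_{Q_R}$, and put $V_t=r+\tau+\sigma\wedge t$. Evaluated on the same path, the drifts of the two observation processes are magnetisations in external fields that differ by $j-j'$. By (A1), they differ by at most $G_{V_t}|j-j'|$. By Girsanov's theorem, the likelihood ratio is a martingale with second moment at most $e^I$, where
\[
I=\int_0^\infty\big\|G_{V_t}|j-j'|\big\|_{L^2(\sigma>t)}^2\,dt\;.
\]
The full observation determines the field in $Q_R$, so
\begin{equation}\label{e:harnack}
\scal F_{r+\tau,j}\le e^{I/2}\scal F_{r+\tau,j'}^{1/2}\;.
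\end{equation}

For $k\ge1$, let $D_k$ consist of the points of $D$ whose distance to $\Lambda\setminus D$ lies in $(2^{-k-1},2^{-k}]$, and let $D_0$ be the rest of $D$. The operators $G_{V_t}$ vanish off $D$ and are bounded on $L^2(D)$ by Lemma~\ref{lem:two}. Apply Lemma~\ref{lem:ramp}(i) with $E=Q_R$. Apply also Lemma~\ref{lem:ramp}(ii) with $E=\Lambda\setminus D$ at level $2^{6k}\le\eps^{-6}$, and take the adjoint. This yields
\[
\|\one_{\sigma>t}G_{V_t}\one_{D_k}\|_{L^2\to L^2}\lesssim\min\big\{(1+t)^{-2/3},e^{-c2^{k/4}}\big\}\le(1+t)^{-3/5}e^{-c2^{k/4}/10}\;.
\]
Summing over $k$ and using \eqref{e:g}, we obtain $\E I\lesssim M^2$. Now \eqref{e:compare} follows by averaging \eqref{e:harnack} over $\{I\le N\}$ and using Markov's inequality on the complement.

\emph{The limit.} The bound \eqref{e:compare} passes to weak limits for cylinder functions. It then extends to all $\F_{Q_R^\circ}$-measurable $0\le F\le1$, by approximation in $L^1$ of the sum of the two limits. Using it in both directions, we see that a state is locally equivalent to the torus measure with the same $\lambda,r$ and zero field.

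It remains to change $r$ on a fixed torus. By (A2) and Lemma~\ref{lem:two}, the partition function satisfies $0\le\partial_r^2\log\mathcal Z\le\frac12L^3\int(G^r)^2\le K$, locally uniformly in $r$. Thus the second moment $\mathcal Z(2r'-r)\mathcal Z(r)/\mathcal Z(r')^2$ of the relative density is bounded uniformly in $\eps$, and the limits for different $r$ are equivalent.
\end{proof}

\subsection{Conditional expectations in the continuum}

A function of the lattice field on a set could retain information that the continuum field on that set has lost. The next lemma excludes this for Lipschitz functions.

\begin{lemm}\label{lem:lip}
Let $\nu_n\to\nu$ define a state, and let $S$ be a compact subset of $\R^3$ or of $\Pi$. Let $m_n\colon L^2(S)\to\R$ be uniformly bounded and uniformly Lipschitz, where surface measure is used in the second case. Let $(\phi,X)$ be a subsequential limit in law of $(\phi,m_n(\phi|_S))$ under $\nu_n$. In the first case, $X$ is $\F_O$-measurable for every open $O\supset S$. In the second case, $X$ is a function of $\phi_0$.
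\end{lemm}

\begin{proof}
First work on a fixed large torus with $h=0$, restricting all fields to $\Pi$ in the second case. By (A5) and the discrete trace theorem, $\phi=Z+\psi$, where $\psi$ is tight in $L^2$ and $Z$ is a stationary Gaussian field with spectral density $\hat C(p)\lesssim(1+|p|)^{-1}$.

Let $\chi$ be the product of normalised lattice tent functions of dyadic width $\delta$. Then $0\le\hat\chi\le1$ and $1-\hat\chi(p)\lesssim\delta|p|$. Let $Z'$ be an independent Gaussian field with spectral density $(1-\hat\chi^2)\hat C$, so that $\tilde Z=\chi*Z+Z'$ has the law of $Z$. The chaos expansion and the inequality $1-\prod\hat\chi(p_i)\le\sum(1-\hat\chi(p_i))$ give, for deterministic $a\in L^2$,
\[
\E|m_n(Z+a)-m_n(\tilde Z+a)|^2\le2\operatorname{Lip}(m_n)^2\,\sup_p(1-\hat\chi(p))\hat C(p)\lesssim\delta\;.
\]
The difference is uniformly Lipschitz in $a$. By a finite net argument, its supremum over any compact set of $a$ tends to zero in probability as $n\to\infty$ and then $\delta\to0$. By tightness, we may thus take $a=\psi$. Also $\|\psi-\chi*\psi\|_{L^2}\to0$ in probability. Hence $m_n(\phi)-m_n(\chi*\phi+Z')\to0$. Averaging over $Z'$ and setting $\hat m_n(a)=\E\,m_n(a+Z')$, we obtain
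\begin{equation}\label{e:mollify}
\lim_{\delta\to0}\limsup_{n\to\infty}\E|m_n(\phi)-\hat m_n(\chi*\phi)|=0\;.
\end{equation}

The integrand is bounded and depends only on the field near $S$. By \eqref{e:compare}, \eqref{e:mollify} holds under $\nu_n$ as well. For fixed $\delta$, a subsequence of $\hat m_n$ converges uniformly on compact subsets of $L^2(S)$, by the Arzel\`a--Ascoli theorem. Moreover, $\chi*\phi$ and its gradient have bounded second moments, so $\chi*\phi$ converges in law in $L^2(S)$, jointly with $\phi$. Thus $X$ is an $L^1$ limit of functions of the mollified continuum field on $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cond}]
We may assume that $F$ is a cylinder function, dominated by $f$. Write $\Sigma=\partial Q_R$. Until we pass to the limit, expectations refer to the lattice.

(i) For $T\ge2$, let $\tau'=T\one_{Q_{R+2-1/T}}$ and $\tau=\tau'\one_{Q_{R-3/2}^c}$. Both profiles dominate $\rho_\Sigma\wedge T$. Put $\rho=(\rho_\Sigma-T)_+$. By \eqref{e:filter}, \eqref{e:cov} and Lemma~\ref{lem:ramp}(i) with $p=\infty$,
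\[
\E(\E_{\tau+\rho}F-\E_\tau F)^2\le K_R\int_T^\infty t^{-4/3}dt\lesssim K_RT^{-1/3}\;,
\]
and the same holds for $\tau'$. The profiles $\tau+\rho$ and $\tau'+\rho$ reveal $\Sigma$ and agree outside $Q_R$. Since the interaction is between nearest neighbours, $\E_{\tau+\rho}F=\E_{\tau'+\rho}F$.

Let $F'$ be a cylinder function supported in $Q^\circ_{R+2}$. For large $T$, it is within $O(T^{-1/2})$ in $L^2$ of $F'(y_T/T)$, which is known under $\tau'$. Therefore $\E[F'F]=\E[F'\,\E_\tau F]+O(T^{-1/6})$, uniformly in $n$. Apply Lemma~\ref{lem:lip} to $m_n=\E[\E_\tau F|\phi]$. We obtain uniformly bounded $\F_O$-measurable variables $X_T$ such that $\nu(F'F)=\lim_T\nu(F'X_T)$ for all such $F'$. Hence $\nu(F|\F_{Q^\circ_{R+2}})$ is the weak limit of the $X_T$.

(ii) Take an integer $R$ with $\supp f\subset Q_{R-3}$, and put $\tau_s=(s/\eps)\one_{\Pi\cap Q_R}$ for $s\in(0,\infty]$. For an arbitrary constant external field $h$, define
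\[
\mathsf e(h)=\E\big(\E_{\tau_\infty+\rho_\Sigma}F-\E_{\tau_s}F\big)^2\;.
\]
We claim that
\begin{equation}\label{e:error}
\mathsf e(h)\le K\int_{\dist(z,\Sigma)\le1}\Cov(\phi(f),\phi(z))\,dz+K_R\eps^2+K_R\int_s^\infty\frac{\log^2(2+s')}{s'^2}\,ds'\;,
\end{equation}
where $K$ does not depend on $R$, and no constant depends on $s$ or $h$.

First add $\rho_\Sigma$ to $\tau_s$, and use \eqref{e:filter}. For $t\le\eps^{-6}$, bound one factor of the squared covariance by $Ke^{-ct^{1/24}}$, using \eqref{e:cov} and Lemma~\ref{lem:ramp}(ii), and bound the mean of the other factor by \eqref{e:annealed}. For $t>\eps^{-6}$, bound both factors by $Kt^{-2/3}$. This gives the first two terms in \eqref{e:error}.

Next increase $s$ to $\infty$. Since $\Sigma$ is now revealed, the potential outside $Q_R$ has no effect inside $Q_R$. By monotonicity, $G_{r+\tau_{s'}+\rho_\Sigma}f$ is thus bounded by the function in Lemma~\ref{lem:wall}, where the whole plane is observed. Now \eqref{e:filter}, with $s'=s+\eps t$, gives the third term.

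We also need to vary the external field. For $h'>h$, use the FKG inequality to couple the two fields monotonically, and use the same noise $B$. For any $\tau$, the fields \eqref{e:field} and the revealed values are then ordered. Since $\phi(f)\pm F$ are increasing, the two versions of $\E_\tau F$ differ by at most the difference of the two versions of $\E_\tau\phi(f)$. The latter has mean $\|f\|_{L^1}(M(h')-M(h))$. As $\mathsf e$ is a difference of two terms of the form $\E(\E_\tau F)^2$, we get
\begin{equation}\label{e:vary}
|\mathsf e(h')-\mathsf e(h)|\le4\|F\|_\infty\|f\|_{L^1}|M(h')-M(h)|\;.
\end{equation}

Now let $\delta\in(0,1)$. By \eqref{e:phase}, there is $\eta>0$ with $|M_n(h_n\pm\eta)-M_n(h_n)|\le\delta$ for large $n$. By the mean value theorem, there is $h_n'$ between $h_n$ and $h_n\pm\eta$ with $M_n'(h_n')\le1/\eta$. At this field,
\[
\int\Cov(\phi(f),\phi(z))\,dz=\|f\|_{L^1}M_n'(h_n')\le\|f\|_{L^1}/\eta\;.
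\]
Among $\lceil1/(\eta\delta)\rceil$ values of $R$ with disjoint shells, there is therefore one for which the first term of \eqref{e:error} is $O(\delta)$. Along a subsequence, this $R$ does not depend on $n$. Choosing $s$ large and using \eqref{e:vary}, we find $\limsup_n\mathsf e(h_n)\lesssim\delta$.

Let $F'$ be a cylinder function supported in $\{x_0<0\}$. The profile $\tau_\infty+\rho_\Sigma$ reveals the boundary of the upper half of $Q_R$, so it makes $F$ and $F'$ conditionally independent. Hence
\[
|\E[F'F]-\E[F'm_n]|\le\|F'\|_\infty\sqrt{\mathsf e(h_n)}\;,\qquad m_n=\E[\E_{\tau_s}F|\phi]\;.
\]
The function $m_n$ depends only on the field on $\Pi\cap Q_R$, and its gradient with respect to surface measure is bounded by $Ks$. By Lemma~\ref{lem:lip}, there is a function $X$ of $\phi_0$ with $|\nu(F'(F-X))|\lesssim\sqrt\delta\,\|F'\|_\infty$ for all such $F'$. Thus $\nu(F|\F_{\{x_0<0\}})$ is within $O(\sqrt\delta)$ of $X$ in $L^1$, and $\delta$ was arbitrary.
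\end{proof}

\subsection{The sum rule}

\begin{proof}[Proof of Lemma~\ref{lem:spec}]
Let $\hat S_n$ be the Fourier transform of the two-point function of $\nu_n$, let $\hat p^2$ be the symbol of $-\Delta$, and let $\bar\phi$ be the spatial average of $\phi$. By (A2) and (A4),
\[
\nu_n(\phi(0)^2)\ge G^{s_0}(0)\ge L^{-3}\sum_{p\neq0}\hat p^{-2}-K\;.
\]
By (A1) and (A5), $\nu_n(\bar\phi^2)$ is bounded. Hence $L^{-3}\sum_{p\ne0}(\hat p^{-2}-\hat S_n(p))$ is bounded, and its terms are nonnegative by (A3). The spectral measure of $\nu$ is therefore the sum of an atom at $0$ and a density $\hat S$, and $\Gamma(p)=|p|^2-|p|^4\hat S(p)$ satisfies
\begin{equation}\label{e:sumrule}\Gamma\ge0\;,\qquad\int_{\R^3}\Gamma(p)|p|^{-4}\,dp<\infty\;.
\end{equation}

Reflection positivity and translation invariance give the usual spectral representation in energy and spatial momentum \cite[Chapter~6]{GJ}. For almost every $\mathbf p$, there is a positive measure $\varrho_{\mathbf p}$ on $(0,\infty)$ with
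\[
\hat S(p_0,\mathbf p)=\int\frac{\varrho_{\mathbf p}(d\omega)}{p_0^2+\omega^2}\;,\qquad\sigma_g(d\omega)=\int|\hat g(\mathbf p)|^2\,\frac{\varrho_{\mathbf p}(d\omega)}{2\omega}\,\frac{d\mathbf p}{(2\pi)^2}\quad\text{on }(0,\infty)\;.
\]
Since $\hat S\le|p|^{-2}$, the mass of $\varrho_{\mathbf p}$ is at most one. Consequently,
\[
\frac{\partial\Gamma}{\partial(p_0^2)}\ge\int\Big(1-\frac{|p|^2}{p_0^2+\omega^2}\Big)^2\varrho_{\mathbf p}(d\omega)\ge0\;.
\]
By cubic symmetry, $\Gamma$ is increasing in each $|p_i|$, up to a null set. Its essential supremum $\Gamma^*(N)$ over $[-N,N]^3$ is thus at most its average over $[N,2N]^3$. Summing \eqref{e:sumrule} over these cubes for dyadic $N$ gives $\int_1^\infty\Gamma^*(N)N^{-2}dN<\infty$.

Now $0\le1-p_0^2\hat S(p)\le\min\{1,(|\mathbf p|^2+\Gamma(p))/|p|^2\}$. Splitting the integral at $|p_0|=1+|\mathbf p|$, we get
\[
\int_\R\Big(1-\varrho_{\mathbf p}(\R_+)+\int\frac{\omega^2\varrho_{\mathbf p}(d\omega)}{p_0^2+\omega^2}\Big)dp_0=\int_\R(1-p_0^2\hat S)\,dp_0\lesssim1+|\mathbf p|\;.
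\]
Therefore $\varrho_{\mathbf p}$ has mass exactly one and $\int\omega\,d\varrho_{\mathbf p}\lesssim1+|\mathbf p|$. Both claims follow.
\end{proof}

\appendix

\section{On the results used from the literature}\label{app:known}

\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item For all $V$ and $j$, the measure $\scal\cdot_{V,j}$ satisfies the FKG inequality, and
\[
0\le\Cov_{V,j}(\phi(x),\phi(z))\le G_V(x,z)\;.
\]
The upper bound is \cite[Corollary~1.3]{DSS}, extended to $\phi^4$ spins in \cite[Section~2]{BD}.

\item The Griffiths, Lebowitz and GHS inequalities hold \cite[Chapter~4]{GJ}. We use them as follows. At $j=0$, one has $\scal{\phi(x)^3\phi(z)}\ge0$ and $0\le\Cov(\phi(x)^2,\phi(z)^2)\le2G_V(x,z)^2$, and $G_V$ is decreasing in $V$. The moment $\scal{\phi(x)^2}_{r,h}$ increases with $|h|$, and $M$ is concave on $[0,\infty)$.

\item The measure $\scal\cdot_{r,h}$ is reflection positive, and $\scal{e^{\phi(f)}}_{r,h}\le\exp\frac12\scal{f,(-\Delta)^{-1}f}$ whenever $\int f=0$ \cite{FSS}. In particular, the Fourier transform of its two-point function is at most $\hat p^{-2}$ for $p\ne0$.

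\item The skeleton inequality
\[
\scal{\phi(x)^3\phi(z)}_{V,0}\ge3G_V(x,x)G_V(x,z)-6\lambda\int G_V(x,x')^3G_V(x',z)\,dx'
\]
holds \cite{BFS2}. There is $s_0$ such that $\|G^s-C_s\|_{L^1}+\|G^s-C_s\|_{L^\infty}\le K$ for all $s\ge s_0$, uniformly in $\eps$ and $L$. See \cite{BFS3} and, for tori, \cite[Section~4]{BD}. We take $s_0\ge|r|+1$.

\item For $h=0$ and every $r$, the second moment of $\phi(f)$ is bounded uniformly in $\eps$ and $L$ for each test function $f$. By averaging over translations, the same holds for $\bar\phi$. On a fixed torus, there is a coupling $\phi=Z+\psi_1+\psi_2$ in which $Z$ is a massive lattice free field, and the discrete norms $\|\psi_1\|_{\CC^{1/3}}$ and $\|\psi_2\|_{H^{3/4}}$ are tight as $\eps\to0$ \cite[Section~4]{GH}.

\item On a fixed torus, $\scal\cdot_{r,0}$ converges to the invariant measure of the dynamical $\Phi^4_3$ model \cite[Section~2]{HSt}. For each test function $f$ and all large tori, this measure integrates $\exp(c\,\phi(f)^4)$ for some $c>0$ \cite[Theorem~1.1]{HSt}. The dynamic is strong Feller \cite{HM} and has full support \cite{HSc}, so its transition probabilities are equivalent to the invariant measure.

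\item Let $\CL=\partial_t+1-\Delta$ on $\T^3_L$, and let $\CC^\alpha$ be the H\"older--Besov spaces. Let $Z$ and $Y$ be the stationary solutions of $\CL Z=\sqrt2\xi$ and $\CL Y={:}Z^3{:}$, where $\xi$ is space-time white noise. For small $\kappa>0$, they have all moments in $\CC^{-1/2-\kappa}$ and $\CC^{1/2-\kappa}$ respectively. By \cite{JP}, for a suitable initial condition independent of the future noise, the dynamical $\Phi^4_3$ model has the global solution $u=Z-\lambda Y+e^{-W}(X+v)$, where $\CL W=3\lambda{:}Z^2{:}$ and
\begin{equation}\label{e:JP}
\CL v=\mathcal N(v):=-2\nabla W\cdot\nabla v-\lambda e^{-2W}v^3+A_2v^2+A_1v+A_0\;.
\end{equation}
All these processes are adapted and continuous in time, with $W,X\in\CC^{1-\kappa}$, $A_i\in\CC^{-1/2-\kappa}$ and $v\in\CC^{3/2-2\kappa}$. The process $W$ is parabolically $(1-\kappa)$-H\"older. The same change of variables holds for the renormalised equation with mollified noise, whose coefficients converge in probability in these spaces. Equation \eqref{e:JP} is classically well-posed, by Schauder and product estimates.
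\end{enumerate}

The counterterms in these references differ from $a_\eps$ by finite amounts, which only changes the origin of $r$. Results stated for $\lambda=1$ extend to $\lambda>0$ by scaling.

\section{On the two-point function}\label{app:two}

The first lemma is a version for potentials of the Simon--Lieb inequality \cite{Sim,Lie}. Its proof follows the random walk method of \cite{BFS1}.

\begin{lemm}\label{lem:SL}
For every finite $P\ge0$, one has $G_V\le G_{V+P}+G_{V+P}PG_V$ pointwise.
\end{lemm}

\begin{proof}
By a limit, we may assume that $V$ is finite. Let $\omega$ be the random walk with generator $\Delta$, let $\ell_t$ be its occupation density, and let $\mathcal Z(V)$ be the partition function at $j=0$. The random walk representation \cite{BFS1} reads
\[
G_V(x,z)=\int_0^\infty\mathbf E_x\big[\delta_z(\omega_t)\,w_V(\ell_t)\big]dt\;,\qquad w_V(\ell)=e^{-\int(V+a_\eps)\ell-\lambda\int\ell^2}\,\frac{\mathcal Z(V+2\lambda\ell)}{\mathcal Z(V)}\;.
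\]
One checks that $w_V(\ell+\ell')=w_V(\ell')\,w_{V+2\lambda\ell'}(\ell)$. By (A2), the mixed derivatives of $\log\mathcal Z$ are nonnegative, so $e^{-\int P\ell}w_V(\ell)\le w_{V+P}(\ell)$. Insert into the representation the identity
\[
1=e^{-\int P\ell_t}+\int_0^tP(\omega_s)e^{-\int P\ell_s}\,ds\;.
\]
The first term contributes at most $G_{V+P}(x,z)$. In the second term, split the walk at time $s$, at the point $x'=\omega_s$, and fix the later piece, with occupation density $\ell'$. The earlier piece integrates to at most $G_{V+P+2\lambda\ell'}(x,x')\le G_{V+P}(x,x')$. The later piece then integrates to $G_V(x',z)$.
\end{proof}

For $f\ge0$ and $u=G_Vf$, integration by parts gives
\begin{equation}\label{e:SD0}
(-\Delta+V+a_\eps)u(x)+\lambda\scal{\phi(x)^3\phi(f)}_{V,0}=f(x)\;.
\end{equation}
Suppose that $V\ge s\ge s_0$, and put $J=6\lambda^2(G^s)^3$ and $d_V(x)=G^s(0)-G_V(x,x)\ge0$. By (A4), $G^s(0)\ge C_1(0)-K\sqrt s$ and $\int(G^s)^3\le\int C_1^3+K$. The skeleton inequality therefore turns \eqref{e:SD0} into
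\begin{equation}\label{e:SD}
\big(-\Delta+V-K\sqrt s-3\lambda d_V\big)u\le f+J*u-\|J\|_{L^1}u\;.
\end{equation}

\begin{lemm}\label{lem:two}
For every $r$, one has $G^r(x)\lesssim1+(|x|\vee\eps)^{-1}$. After increasing $s_0$, one has $\int e^{\theta_s|x|}G^s(x)\,dx\lesssim1/s$ for $s\ge s_0$, where $\theta_s=c\min\{\sqrt s,1/\eps\}$.
\end{lemm}

\begin{proof}
For masses at least $s_0$, the first bound follows from (A4). By Lemma~\ref{lem:SL}, $G^r\le G^{s_0}+(s_0-r)G^{s_0}*G^r$. By (A3)--(A5), the convolution is bounded by a multiple of
\[
\scal{\bar\phi^2}_{r,0}+L^{-3}\sum_{p\neq0}\hat p^{-2}\min\{1,\hat p^{-2}\}\lesssim1\;.
\]

For the second bound, let $0\le\theta\le\theta_s$, $w(x)=\exp\sqrt{1+\theta^2|x|^2}$ and $N(\theta)=\int wG^s$. Here $|x|$ is the distance on the torus, so $w$ is the minimum of the translates of a smooth function. Thus $\Delta w\le K\theta^2w$ and $w(x+z)\le e^{\theta|z|}w(x)$. Splitting at $|z|=(1+\theta)^{-1}$ and using the first bound, we get
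\[
\int J(z)(e^{\theta|z|}-1)\,dz\lesssim1+(1+\theta)^2N(\theta)\;.
\]
Testing \eqref{e:SD} for $V=s$ and $f=\delta_0$ against $w$ then gives
\[
\big(s-K\sqrt s-K(1+\theta)^2(1+N(\theta))\big)N(\theta)\le e\;.
\]
For $c$ small and $s_0$ large, $N(\theta)\le1$ therefore implies $N(\theta)\le2e/s<1$. For $\theta=0$, the terms with $J$ cancel, so $N(0)\le2e/s$. The claim follows by continuity in $\theta$.
\end{proof}

\begin{lemm}\label{lem:ramp}
Let $E$ be a set, let $\rho_E$ be given by \eqref{e:ramp}, and let $t\ge0$ and $V\ge r+\rho_E\wedge t$. For $f\ge0$ and $p\in\{2,\infty\}$, put $u=G_Vf$ and $\mathsf n=\|f\|_{L^p}+\|u\|_{L^p}$. With constants independent of $E$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\|u\|_{L^p(\rho_E>t)}\lesssim(1+t)^{-2/3}\,\mathsf n$.
\item If $t\le\eps^{-6}$ and $f$ vanishes within distance $2$ of $E$, then $\|u\|_{L^p(\rho_E>t)}\lesssim e^{-ct^{1/24}}\mathsf n$.
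\end{enumerate}
\end{lemm}

\begin{proof}
We may assume that $t$ is large. Put $s=t/300$ and $\delta=(1+t)^{-1/8}$. Then $V\ge s$ within distance $\delta$ of $\{\rho_E>t\}$. Lemma~\ref{lem:SL} with $P=(s-V)_+\le2s$ gives
\[
u\le G^s*f+2s\,(G^s\one_{|\cdot|>\delta})*u\qquad\text{on }\{\rho_E>t\}\;.
\]
If $t\le\eps^{-6}$, then $\theta_s\delta\ge ct^{1/6-1/8}=ct^{1/24}$, and both claims follow from Lemma~\ref{lem:two} and Young's inequality. If $t>\eps^{-6}$, use \eqref{e:SD0} and (A2) to get $(V+a_\eps)u\le f+\Delta u$ wherever $V$ is finite. Since $a_\eps\ge-K/\eps$, this gives $\|u\|_{L^p(\rho_E>t)}\lesssim\eps^{-2}t^{-1}\mathsf n\le t^{-2/3}\mathsf n$.
\end{proof}

The last lemma shows that a single plane screens almost as well as it does for the free field.

\begin{lemm}\label{lem:wall}
Let $f\ge0$ be bounded with compact support. For $s>0$, the function $u=G_{r+(s/\eps)\one_\Pi}f$ satisfies $u\lesssim s^{-1}\log(2+s)$ on $\Pi$.
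\end{lemm}

\begin{proof}
Let $V=s_0+(s/\eps)\one_\Pi$, $G=G^{s_0}$ and $\bar u=G_V1$. The function $\bar u$ depends only on $x_0$ and is bounded by $\int G\lesssim1$. Since $u\lesssim1$, Lemma~\ref{lem:SL} gives $u\le G_V(f+(s_0-r)u)\lesssim\bar u$.

Apply \eqref{e:SD} to $\bar u$, with mass $s_0$, and test it against a fixed smooth $w\ge0$ supported in $Q_1$ and positive at the origin. Since $\int J(z)(|z|\wedge1)\,dz\lesssim1$, we obtain
\begin{equation}\label{e:wall}
s\,\bar u(0)\lesssim1+\int_{Q_1}d_V\;.
\end{equation}
The plane itself contributes at most $K\eps G(0)\lesssim1$ to this integral. For $0<|x_0|\le1$, we bound $d_V$ in two ways.

First, condition $\scal\cdot_{s_0,0}$ on the planes $x_0=0$ and $x_0=L/2$. The values of $\phi$ at $x$ and at its mirror image become independent and identically distributed. The mean conditional variance of $\phi(x)$ is therefore $G(0)-G(2x_0,\mathbf 0)$. By (A1) and (A2), the conditional variance is at most $G_V(x,x)$. Hence $d_V(x)\le G(2x_0,\mathbf 0)\lesssim|x_0|^{-1}$.

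Second, differentiating in $s$ and using the Lebowitz inequality gives
\[
d_V(x)\le s\int_\Pi G(x-z)^2\,dz\lesssim s\log(2/|x_0|)\;.
\]
Here we used Lemma~\ref{lem:two} and, for $|x-z|>1$, the bound
\[
\int_\Pi G(x-z)\,dz\le L^{-1}\sum_{p_0}\hat G(p_0,\mathbf 0)\lesssim1\;,
\]
which follows from (A3) and (A4). The right-hand side of \eqref{e:wall} is thus at most a multiple of $1+\int_0^1\min\{x^{-1},s\log(2/x)\}\,dx\lesssim\log(2+s)$.
\end{proof}

\end{document}
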